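# Radiative Collapse of a Classical Atom in the Maxwell–Lorentz Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two extended particles of opposite charge which are coupled to the Maxwell field and start on a Kepler ellipse of large size $R$. We prove that they spiral inward according to the law predicted by Larmor's formula, reach a distance of order one at the time $cR^3(1+O(R^{-1/2}))$ with an explicit $c$, and never separate again. The charges need not be small. The charge density satisfies the Wiener condition, or a weaker nonresonance condition. The proof combines the invertibility of the symbol of the linearized self-force, effective equations for $N$ charges with errors uniform in time, and averaging over both the Kepler motion and its precession.

## 1. Introduction

This paper concerns the instability of the planetary atom in classical electrodynamics. By Larmor's formula of 1897, an accelerated charge loses energy to radiation. An electron in Rutherford's model should therefore fall into the nucleus, and this was the starting point of Bohr's theory [5]. The usual computation of the lifetime inserts a Kepler orbit into the radiation formulas and averages over one revolution [13, §75]. It presupposes that the coupled system of charges and field stays close to a Kepler motion during the whole fall. Here we prove this, and derive the lifetime from the field equations.

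We use Abraham's model of rigid charges [1, 15], in Heaviside units with $c=1$. The particles have positions $q_j$, velocities $v_j=\dot q_j$, charges $e_j\neq0$ and bare masses $m_j>0$, $j=1,\dots,N$. The field $F=(E,B)$ and the particles obey

$$\dot E=\nabla\wedge B-\sum_j e_j\rho(y-q_j)v_j,\quad \dot B=-\nabla\wedge E,\quad \nabla\cdot E=\sum_j e_j\rho(y-q_j),\quad\nabla\cdot B=0, \tag{1.1}$$

$$\frac{d}{dt}\frac{m_jv_j}{\sqrt{1-v_j^2}}=e_j\int\rho(y-q_j)\,[E+v_j\wedge B]\,dy. \tag{1.2}$$

The form factor is real and satisfies

$$\rho\in C_0^\infty(\mathbb R^3),\qquad \rho\text{ is radial},\qquad \rho(y)=0\ \text{ for }|y|\ge R_\rho,\qquad\int\rho=1. \tag{1.3}$$

Our results hold for all charges and masses under the Wiener condition

$$\hat\rho(k)=(2\pi)^{-3/2}\int e^{-ik\cdot y}\rho(y)\,dy\ne0,\qquad k\in\mathbb R^3. \tag{1.4}$$

An example is a multiple of $e^{-y^2}(\rho_1*\rho_1)$, where $\rho_1\ge0$ is a radial bump function. For any other $\rho$ satisfying (1.3), they hold if the ratios $m_j/e_j^2$ avoid a countable set.

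Let $N=2$ and $e_1e_2<0$. We show that an initial ellipse with large semi-latus rectum $p_0$ and eccentricity $\varepsilon_0$ shrinks to a size independent of $p_0$ at the time

$$t_*=\frac{2p_0^3}{3\beta\,\eta_0(1+\eta_0)^2}\Big(1+O(p_0^{-1/2})\Big),\qquad \eta_0=\sqrt{1-\varepsilon_0^2}. \tag{1.5}$$

The constant $\beta$ is given in (2.5). For a circular orbit around a heavy nucleus of charge $-e_1$, this reduces to the textbook value $p_0^3/(4r_e^2)$, where $r_e$ is the classical radius of the light particle.

We now describe the earlier results. The closest are those of Kunze and Spohn, for $N$ charges at distances of order $R$ with speeds of order $R^{-1/2}$. They justified Darwin's Lagrangian [6] in [11], and the radiation reaction term in [12]. These theorems require small charges and cover times $O(R^{3/2})$, that is, a bounded number of revolutions. In such a time, radiation removes only a fraction $O(R^{-3/2})$ of the binding energy. The adiabatic theorem for one charge [10] also stops before the damping time. Longer times are accessible in the linear Sommerfeld–Page approximation [16]. Inspiral laws have been computed from formally derived equations in [13, 17], and for gravitating binaries in [14]. We know of no previous proof of an inspiral law from the coupled equations (1.1)–(1.2).

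There are two difficulties. First, the self-force is of the same order as the inertial term. Unless the charge is small, it cannot be estimated as a perturbation. Second, the fall takes of order $R^{3/2}$ revolutions, so a Gronwall comparison with an effective trajectory gives nothing.

For the first difficulty we use the method of Imaykin, Komech and Spohn [7], who proved asymptotic stability of one uniformly moving neutral particle without a weak coupling assumption. They eliminate the field from the linearized system and obtain a closed convolution equation for the particle. The Wiener condition excludes zeros of its symbol at real nonzero frequencies. The zero at frequency $0$ comes only from the motion along the solitary manifold and can be divided out. Convolution estimates and majorants then control the nonlinear terms. A related use of (1.4) near a stationary state appears in [9]. We apply this scheme to each particle of a bound pair, and develop it as follows.

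I. We write the convolution equation for the acceleration and its derivatives. This removes the secular modes, needs no neutrality, and gives bounds in terms of the *current* distance between the particles.

II. We deduce the Darwin equations with radiation reaction for $N$ arbitrary charges, with constants independent of the length of the time interval.

III. The Abraham model is not Lorentz invariant, so the recoil of the atom exerts a torque on the orbit. Our bound for this torque is as large as the radiative torque. We remove it by a second averaging, over the precession of the ellipse.

Section 2 states the results. Sections 3–5 derive the effective equations from a linear estimate, which is proved in Section 8. Section 6 contains the modulation equations for the orbit, and Section 7 the proof of the collapse. Explicit computations are placed in Appendices A–C.

## 2. Main Results

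### 2.1. Existence of Dynamics

We use the standard existence theorem; see [8] for one particle and [3, 11] for several.

**Proposition 2.1.** *Let $|v_j^0|<1$, and let $F^0\in L^2$ satisfy the constraints in (1.1). Then (1.1)–(1.2) has a unique global solution with $F\in C(\mathbb R,L^2)$. It conserves the energy*
$$\mathcal H=\sum_j m_j(1-v_j^2)^{-1/2}+\tfrac12\|F\|_{L^2}^2 .$$

A unit charge moving with constant velocity $v$ carries the soliton field $F_v=(E_v,B_v)$, where

$$E_v=-\nabla\varphi_v+v\,(v\cdot\nabla\varphi_v),\qquad B_v=v\wedge E_v,\qquad \hat\varphi_v=\frac{\hat\rho}{k^2-(k\cdot v)^2}. \tag{2.1}$$

Put $r(t)=\min_{j\ne k}|q_j(t)-q_k(t)|$ and $R=r(0)$.

**Definition 2.2.** Let $K\ge1$. The initial data are *$K$-admissible* if $|q_j^0|\le KR$ and

$$F^0=\sum_je_jF_{v_j^0}(y-q_j^0)+Z^0,\qquad |\nabla^lZ^0(y)|\le K(R+|y|)^{-2-l},\quad l=0,1,2, \tag{2.2}$$

where both components of $Z^0\in C^2$ are solenoidal.

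Thus the additional field $Z^0$ may be as strong as the Coulomb field which binds the particles.

### 2.2. The Main Result

Let $\sigma=\rho*\rho$, regarded also as a function of the radius. Define

$$\kappa(\tau)=\tfrac23\tau\sigma(\tau)\quad(\tau\ge0),\qquad d_j(\lambda)=m_j+e_j^2\int_0^\infty e^{-\lambda\tau}\kappa(\tau)\,d\tau .$$

We assume throughout (1.3) and the nonresonance condition

$$d_j(i\omega)\ne0,\qquad\omega\in\mathbb R,\quad j=1,\dots,N. \tag{2.3}$$

It excludes the self-oscillations of Bohm and Weinstein [4]. By Lemma 8.1 it follows from (1.4), and in general it fails for at most countably many values of $m_j/e_j^2$. The renormalized masses are

$$M_j=m_j+\tfrac43e_j^2m_{\rm e},\qquad M_j^*=m_j+\tfrac{16}{15}e_j^2m_{\rm e},\qquad m_{\rm e}=\frac12\int\frac{|\hat\rho|^2}{k^2}\,dk. \tag{2.4}$$

For $N=2$ and $e_1e_2<0$, put $x=q_1-q_2$ and

$$\mu=\frac{M_1M_2}{M_1+M_2},\qquad\alpha=\frac{|e_1e_2|}{4\pi\mu},\qquad\beta=\frac{|e_1e_2|}{24\pi^2}\Big(\frac{e_1}{M_1}-\frac{e_2}{M_2}\Big)^2>0. \tag{2.5}$$

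The Kepler elements of a position $x$ and a velocity $w$ are

$$H_0=\frac{w^2}2-\frac\alpha{|x|},\quad \mathbf h=x\wedge w,\quad h=|\mathbf h|,\quad p=\frac{h^2}\alpha,\quad \eta=\sqrt{-2H_0p/\alpha},\quad\varepsilon=\sqrt{1-\eta^2}.$$

They are defined on the set $\mathcal O=\{H_0<0,\ h>0\}$ of elliptic states. Along a solution we evaluate them at $(x,\dot x)$, and write $p_0,\varepsilon_0,\mathbf h_0$ for their initial values. Finally, let

$$\mathcal T=\frac{2p^3}{3\beta\,\eta(1+\eta)^2}.$$

**Theorem 2.3.** *Let $N=2$, $e_1e_2<0$, $K\ge1$ and $0\le\bar\varepsilon<1$. There exist $p_*$ and $C$ with the following property. Suppose that the initial data are $K$-admissible and*

$$(x(0),\dot x(0))\in\mathcal O,\qquad \varepsilon_0\le\bar\varepsilon,\qquad p_0\ge p_*^2,\qquad|M_1v_1^0+M_2v_2^0|\le K/R. \tag{2.6}$$

*Then there is a first time $t_*<\infty$ at which $p=p_*$, and the following statements hold.*

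*i) For $0\le t\le t_*$ the state remains in $\mathcal O$, $\varepsilon\le(1+\bar\varepsilon)/2$, and*

$$|t_*-t-\mathcal T(t)|\le Cp(t)^{5/2}, \tag{2.7}$$

$$\Big|\varepsilon^2(t)-\varepsilon_0^2\Big(\frac{p(t)}{p_0}\Big)^{3/2}\Big|+\Big|\frac{\mathbf h(t)}{h(t)}-\frac{\mathbf h_0}{h_0}\Big|\le Cp(t)^{-1/2}. \tag{2.8}$$

*ii) The total angle swept by $x$ is*

$$\int_0^{t_*}\frac{h}{|x|^2}\,dt=\frac{\sqrt\alpha}{3\beta}\,p_0^{3/2}+O(p_0). \tag{2.9}$$

*iii) $|q_1(t)-q_2(t)|\le C$ for all $t\ge t_*$.*

Here and below, constants depend only on $N,\rho,e_j,m_j,K,\bar\varepsilon$, and never on $R$ or on time. Formula (1.5) is (2.7) at $t=0$. The last condition in (2.6) says that the atom is initially almost at rest. The theorem does not determine the orbital phase modulo $2\pi$, nor the motion inside the final distance $C$.

The proof uses a result for any $N\geq2$. Put $r_{jk}=|q_j-q_k|$, $n_{jk}=(q_j-q_k)/r_{jk}$, and

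$$U=\sum_{j<k}\frac{e_je_k}{4\pi r_{jk}},\qquad \mathcal D=-\sum_k\frac{e_k}{M_k}\nabla_{q_k}U,\qquad L=\sum_j\tfrac12M_jv_j^2-U+L_1,$$

$$L_1=\sum_j\tfrac18M_j^*|v_j|^4+\sum_{j<k}\frac{e_je_k}{8\pi r_{jk}}\big[v_j\cdot v_k+(n_{jk}\cdot v_j)(n_{jk}\cdot v_k)\big].$$

So $L$ is the Darwin Lagrangian of [11], and $\mathcal D$ is the second derivative of the dipole moment in the Coulomb dynamics. We write $\phi(t)=(R+t)^{-2}$ and $\phi_1(t)=(R+t)^{-3}$.

**Theorem 2.4.** *For every $K\ge1$ there exist $r_0,c_0$ with the following property. Let the data be $K$-admissible, and suppose that on an interval $[0,T]$ of arbitrary length*

$$r\ge r_0,\qquad r_{jk}\le Kr,\qquad v_j^2\le K/r. \tag{2.10}$$

*Then on this interval, with a constant independent of $T$,*

$$\frac d{dt}\frac{\partial L}{\partial v_j}-\frac{\partial L}{\partial q_j}=\frac{e_j}{6\pi}\frac{d\mathcal D}{dt}+O(r^{-4}+\phi). \tag{2.11}$$

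*If $Z^0=0$, the term $\phi$ can be omitted for $t\ge c_0R$.*

This also bounds the lifetime without any restriction on the eccentricity.

**Corollary 2.5.** *Let $N=2$, $e_1e_2<0$ and $K\ge1$. There exist $r_*,C$ such that for all $K$-admissible data with $R\ge r_*$ and $\sum\frac12M_j|v_j^0|^2+U(q^0)\le-1/(KR)$, the distance $r$ reaches $r_*$ by the time $CR^3$.*

## 3. Elimination of the Field

In Sections 3 and 4 we assume the hypotheses of Theorem 2.4 and write $a_j=\dot v_j$. For $t\le0$ we redefine $q_j(t)=q_j^0+v_j^0t$, $a_j=0$ and $r=R$. By (2.10), all speeds are as small as we wish when $r_0$ is large, and $|\frac d{dt}r^{3/2}|\le C$. Hence, with $I_t=[t-4Kr(t),t]$,

$$r(t)\le R+t,\qquad I_t\subset[t/2-4KR,\,t],\qquad r(s)\asymp r(t)\ \text{ for } s\in I_t. \tag{3.1}$$

A soliton is the retarded field of a uniform motion. By (2.2), the field for $t\ge0$ is therefore the sum of the retarded fields of the extended trajectories and the free field $Z(t)$ with initial value $Z^0$. Equation (1.2) becomes

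$$\mathcal N_j:=\frac{d}{dt}\frac{m_jv_j}{\sqrt{1-v_j^2}}-e_j^2S_j=\sum_{k\ne j}e_je_kX_{jk}+f_j. \tag{3.2}$$

Here $e_j^2S_j$ is the self-force, $e_je_kX_{jk}$ is the force due to particle $k$, and $f_j$ is the force due to $Z$. The self-force has the finite memory $\tau_0=4R_\rho$, and $X_{jk}(t)$ depends only on the motion during $I_t$. Accordingly we use the norms

$$\|u\|_t=\sup_{[t-\tau_0,t]}|u|,\qquad [a^{(l)}]_t=\max_k\sup_{I_t}|a_k^{(l)}|.$$

**Lemma 3.1.** *For $0<t\le T$,*

$$|a_j|+|\dot a_j|+|\ddot a_j|\le C, \tag{3.3}$$

$$|f_j|\le C\phi,\qquad|\dot f_j|\le C(\phi_1+|a_j|\phi),\qquad|\ddot f_j|\le C(\phi_1+|\dot a_j|\phi). \tag{3.4}$$

**Proof.** Since $\|Z^0\|_{L^2}^2\le C/R$, the energy is bounded independently of $R$. Thus $\rho*F$ and all its spatial derivatives are bounded. By (1.1), its first time derivative involves only these quantities and the $v_k$, and its second involves also the $a_k$. Now (1.2) and its first two derivatives give (3.3).

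Kirchhoff's formula gives

$$|\nabla^lZ(t,y)|\le C\sup_{|z-y|=t}\big(|\nabla^lZ^0(z)|+t|\nabla^{l+1}Z^0(z)|\big),\qquad l=0,1.$$

On the supports of the charges $|y|\le KR+t/2+R_\rho$, so $R+|z|\ge c(R+t)$. Hence $|Z|\le C\phi$ and $|\nabla Z|\le C\phi_1$ there. Time derivatives of $Z$ equal spatial ones by the free Maxwell equations, and further spatial derivatives can be moved onto $\rho$. This proves (3.4). □

The next two lemmas are proved in Appendices A and B. Convolution means $\kappa*u(t)=\int_0^{\tau_0}\kappa(\tau)u(t-\tau)\,d\tau$.

**Lemma 3.2.** *Omit the index $j$. For $l=0$, $t>0$, and for $l=1,2$, $t>\tau_0$,*

$$\mathcal N^{(l)}=ma^{(l)}+e^2\kappa*a^{(l)}+O\big(\|v\|_t\|a^{(l)}\|_t+Q_l\big), \tag{3.5}$$

*where $Q_0=0$, $Q_1=\|a\|_t^2$ and $Q_2=\|a\|_t\|\dot a\|_t+\|a\|_t^3$. Moreover, for $t>\tau_0$,*

$$\mathcal N=\frac d{dt}\Big(Mv+\tfrac12M^*v^2v\Big)-\frac{e^2}{6\pi}\dot a+O\big(|v|^4|a|+\|a\|_t^2+|v||\dot a|+\|\ddot a\|_t\big). \tag{3.6}$$

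**Lemma 3.3.** *i) $|X_{jk}|\le C(r^{-2}+r^{-1}[a]_t)$.*

*ii) If $I_t\subset(0,T]$ and $[a]_t\le Cr^{-2}$, then*

$$\dot X_{jk}=\frac d{dt}\frac{n_{jk}}{4\pi r_{jk}^2}+O(r^{-4}+r^{-1}[\dot a]_t),\qquad \ddot X_{jk}=O(r^{-5}+r^{-2}[\dot a]_t+r^{-1}[\ddot a]_t). \tag{3.7}$$

*iii) Let $e_je_kL_{jk}$ be the interaction term of the pair $j,k$ in $L$. If in addition $[\dot a]_t\le Cr^{-3}$, then*

$$X_{jk}=\Big(\frac\partial{\partial q_j}-\frac d{dt}\frac\partial{\partial v_j}\Big)L_{jk}+\frac{\dot a_k}{6\pi}+O\big(r^{-4}+r^{-1/2}[\dot a]_t+r[\ddot a]_t\big). \tag{3.8}$$

## 4. Bounds for the Accelerations

The following linear estimate replaces the smallness of the charges. It is proved in Section 8.

**Proposition 4.1.** *There exist $\nu,\delta,C>0$ with the following property. If $u$ is bounded and measurable on $[t_0-\tau_0,T]$, and*

$$|m_ju(t)+e_j^2\kappa*u(t)|\le\delta\|u\|_t+g(t),\qquad t_0<t\le T,$$

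*then for these $t$*

$$|u(t)|\le Ce^{-\nu(t-t_0)}\|u\|_{t_0}+C\sup_{t_0<s\le t}e^{-\nu(t-s)}g(s). \tag{4.1}$$

**Proposition 4.2.** *If $r_0$ is large, there is a constant $c_1$ such that*

$$|a_j|\le Cr^{-2},\qquad 0<t\le T, \tag{4.2}$$

$$|\dot a_j|\le C(r^{-7/2}+\phi_1),\qquad|\ddot a_j|\le C(r^{-5}+\phi_1),\qquad c_1R\le t\le T. \tag{4.3}$$

*If $Z^0=0$, the terms $\phi_1$ can be omitted.*

**Proof.** Choose $r_0$ so large that the term $O(\|v\|_t\|a^{(l)}\|_t)$ in (3.5) is at most $\delta\|a^{(l)}\|_t$. The weights $g=r^{-b}$, $0\le b\le5$, and $g=\phi_1$ satisfy $g(s)\le(1+t-s)^5g(t)$ for $0\le s\le t$. For them, the supremum in (4.1) is at most $Cg(t)$.

*Step i)* Suppose that $|a_k|\le Cr^{-b}$ for all $k$, where $b=0$ or $1$. By (3.1), (3.4) and Lemma 3.3 i), the right hand side of (3.2) is $O(r^{-b-1})$. Apply Proposition 4.1 with $u=a_j$ and $t_0=0$. Since $\|a_j\|_0=0$, we get $|a_j|\le Cr^{-b-1}$. The case $b=0$ holds by (3.3), so two applications prove (4.2).

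*Step ii)* Put $b_1=7/2$ and $b_2=5$. We treat first $l=1$ and then $l=2$. Suppose that for some $b\in[0,b_l]$ and $c\geq1$,

$$|a_k^{(l)}|\le C(r^{-b}+\phi_1)\quad\text{for all }k\text{ and }t\ge cR. \tag{4.4}$$

This holds with $b=0$ by (3.3). For $l=2$ we take $c$ so large that the first bound in (4.3) is available for $t\ge cR$.

By (3.1), $I_t\subset[cR,T]$ for $t\ge t_0:=(2c+8K)R$, and $\phi_1(s)\le C\phi_1(t)$ on $I_t$. Differentiate (3.2) $l$ times. By (3.4), (3.5) and (3.7), the function $u=a_j^{(l)}$ satisfies the hypothesis of Proposition 4.1 with

$$g=C\big(r^{-b_l}+r^{-b-1}+\phi_1\big).$$

For $t\ge t_0+R$, the first term in (4.1) is at most $C(R+t)^{-5}\le Cr^{-5}$, by (3.3). Hence (4.4) holds with $\min(b+1,b_l)$ in place of $b$ and a larger $c$. At most five repetitions give $b=b_l$. If $Z^0=0$, then $f_j=0$ and $\phi_1$ never enters. □

## 5. Effective Equations of Motion

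**Proof of Theorem 2.4.** Let $c_0=2c_1+8K$. For $t\le c_0R$ we have $r\asymp R$ if $r_0$ is large. By (4.2), every term of (2.11) is then $O(R^{-2})=O(\phi)$.

For $t\ge c_0R$, the bounds (4.3) hold on $I_t$. Note that $\phi_1\le r^{-3}$ and $r\phi_1\le\phi$. Substituting (3.6) and (3.8) into (3.2), we obtain

$$\frac d{dt}\frac{\partial L}{\partial v_j}-\frac{\partial L}{\partial q_j}=\frac{e_j}{6\pi}\sum_{k=1}^Ne_k\dot a_k+O(r^{-4}+\phi). \tag{5.1}$$

Since $d_k(0)=M_k$ by (8.1), we have $m_k\dot a_k+e_k^2\kappa*\dot a_k=M_k\dot a_k+O(\|\ddot a_k\|_t)$. The derivative of (3.2), together with (3.4), (3.5) and (3.7), therefore gives

$$M_k\dot a_k=-\frac d{dt}\nabla_{q_k}U+O(r^{-4}+\phi_1).$$

This turns (5.1) into (2.11). If $Z^0=0$, neither $\phi$ nor $\phi_1$ appears in this computation. □

**Proof of Corollary 2.5.** Under (2.10), define

$$\mathcal E=\sum_jv_j\cdot\frac{\partial L}{\partial v_j}-L-\frac1{6\pi}\mathcal D\cdot\sum_je_jv_j=\sum_j\tfrac12M_jv_j^2+U+O(r^{-2}).$$

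By (2.11) and (4.2), $\sum e_ja_j=\mathcal D+O(r^{-3}+\phi)$. Hence Larmor's formula holds in the form

$$\dot{\mathcal E}=-\frac{|\mathcal D|^2}{6\pi}+O(r^{-9/2}+r^{-1/2}\phi). \tag{5.2}$$

Choose $K'\ge K$ such that $\sum\frac12M_jv_j^2\le2\mu\alpha/r$ implies $v_j^2\le K'/(2r)$. Consider the maximal interval on which $r\ge r_*$ and $v_j^2\le K'/r$, where $r_*$ is large. For two opposite charges, $|\mathcal D|$ is a positive multiple of $r^{-2}$. By Young's inequality, (5.2) gives $\dot{\mathcal E}\le-cr^{-4}+C\phi^{8/7}$. Thus $u=-\mathcal E-C\int_t^\infty\phi^{8/7}$ satisfies

$$\dot u\ge cr^{-4},\qquad u\le C/r,\qquad u(0)\ge\frac1{KR}-CR^{-9/7}\ge\frac1{2KR}.$$

It follows that $\dot u\ge cu^4$, so the interval has length at most $CR^3$. Moreover $\mathcal E<0$ on it, which gives $\sum\frac12M_jv_j^2\le2\mu\alpha/r$. Hence the interval can end only with $r=r_*$. □

## 6. Modulation Equations for the Orbit

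We now assume the hypotheses of Theorem 2.3 and put $\varepsilon_1=(1+\bar\varepsilon)/2$. A constant $\Lambda>2K$ will be fixed in Section 7. After that, $p_*\ge\Lambda^2$ is chosen large.

**Definition 6.1.** The exit time $t_*$ is the supremum of all $T$ such that on $[0,T]$

$$(x,\dot x)\in\mathcal O,\qquad\varepsilon<\varepsilon_1,\qquad p_*<p<2p_0,\qquad|M_1v_1+M_2v_2|<\Lambda/p. \tag{6.1}$$

For $t<t_*$ we have $p/2\le r\le p/(1-\varepsilon_1)$, $\dot x^2\le2\alpha/r$ and $\Lambda/p\le p^{-1/2}$. So Theorem 2.4 applies, with constants independent of $\Lambda$ and $p_*$.

### 6.1. The Reduced Equations

Put $n=x/r$ and

$$P_j=\frac{\partial L}{\partial v_j},\qquad w=\frac{P_1}{M_1}-\frac{P_2}{M_2},\qquad\Pi=P_1+P_2-\frac{e_1+e_2}{6\pi}\mathcal D.$$

We have $P_j=M_jv_j+O(p^{-3/2})$, and $L$ is translation invariant. Hence, by (2.11),

$$w=\dot x+O(p^{-3/2}),\qquad\Pi=M_1v_1+M_2v_2+O(p^{-3/2}),\qquad\dot\Pi=O(p^{-4}+\phi). \tag{6.2}$$

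The constants in (6.2) do not depend on $\Lambda$. In the rest of this section, constants may depend on $\Lambda$ but not on $p_*$.

Let $\tilde H=-L_1(q,P_1/M_1,P_2/M_2)$. Then

$$v_j=\frac{P_j}{M_j}+\partial_{P_j}\tilde H+O(p^{-5/2}),\qquad \partial_{q_j}L_1=-\partial_{q_j}\tilde H+O(p^{-4}).$$

We express $\tilde H$ through $x$, $w$ and $P=P_1+P_2$. This gives $\tilde H/\mu=H_1+P\cdot Y$ plus terms at least quadratic in $P$, where

$$H_1=-k_1|w|^4-k_2\frac{w^2+(n\cdot w)^2}r,\qquad Y=k_3w^2w+k_4\frac{w+(n\cdot w)n}r. \tag{6.3}$$

Here $k_1=\frac18\mu^3\sum M_j^*M_j^{-4}$ and $k_2=\alpha\mu^2/(2M_1M_2)$ are positive. The values of the real constants $k_3,k_4$ will not be needed. Since $P=O(p^{-1})$ and $P-\Pi=O(p^{-2})$, equation (2.11) gives, with $H=H_0+H_1$,

$$\begin{aligned}\dot x&=\partial_w(H+\Pi\cdot Y)+O(p^{-5/2}),\\ \dot w&=-\partial_x(H+\Pi\cdot Y)-\beta\,\frac{w-3(n\cdot w)n}{r^3}+O(p^{-4}+\phi).\end{aligned} \tag{6.4}$$

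The derivatives are taken at fixed $\Pi$.

A smooth function $f(x,w)$ has *degree* $\gamma$ if $f(\lambda x,\lambda^{-1/2}w)=\lambda^\gamma f(x,w)$. It has *order* $\gamma$ if

$$|\partial_x^i\partial_w^lf|\le C_{il}\,p^{\gamma-i+l/2}\quad\text{for large }p\text{ and }\varepsilon\le(1+\varepsilon_1)/2.$$

The section $p=1$ of this region is compact, so degree $\gamma$ implies order $\gamma$. Replacing $w$ by $\dot x$ changes a function of order $\gamma$ by $O(p^{\gamma-1})$. This is within the errors in (6.8) below, so that formula holds with either choice of Kepler elements.

Introduce

$$\{f,g\}=\partial_xf\cdot\partial_wg-\partial_wf\cdot\partial_xg,\qquad\mathcal R=-\beta r^{-3}\big(w-3(n\cdot w)n\big)\cdot\partial_w .$$

The functions $H_0,H_1,Y$ have degrees $-1,-2,-3/2$. A bracket lowers the sum of the orders by $1/2$, and $\mathcal R$ lowers the order by $3$. For $f$ of order $\gamma$, (6.4) implies

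$$\dot f=\{f,H\}+\Pi\cdot\{f,Y\}+\mathcal Rf+O(p^\gamma\chi),\qquad\chi=p^{-7/2}+p^{1/2}\phi. \tag{6.5}$$

The recoil term $\Pi\cdot\{f,Y\}$ and the radiation term $\mathcal Rf$ are both $O(p^{\gamma-3})$.

### 6.2. Averaging

We use the standard method of correctors [2]. Let $g^t$ be the Kepler flow on $\mathcal O$, and $\Omega=\sqrt\alpha\,\eta^3p^{-3/2}$ its frequency, which depends only on $H_0$. Denote by $\langle f\rangle$ the time average over a period, and set

$$\mathcal Jf=\frac\Omega{2\pi}\int_0^{2\pi/\Omega}t\,(f-\langle f\rangle)\circ g^t\,dt .$$

The operator $\mathcal J$ raises the degree by $3/2$, and integration by parts gives

$$\{\mathcal Jf,H_0\}=f-\langle f\rangle. \tag{6.6}$$

In general $\langle Y\rangle\ne0$, so (6.6) alone does not remove the recoil term. The precession caused by $H_1$ does, by the following lemma, proved in Appendix C.

**Lemma 6.2.** *There is a vector function $G$ of order $1$ such that*

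$$\{G,H\}-Y\quad\text{has order }-5/2. \tag{6.7}$$

**Proposition 6.3.** *Let $I(H_0,\mathbf h)$ be smooth for $H_0<0$, $\mathbf h\ne0$, and of degree $\gamma$. Then there is a function $\tilde I(t)$ on $[0,t_*)$ such that*

$$\tilde I=I+O(p^{\gamma-1/2}),\qquad\frac{d\tilde I}{dt}=\langle\mathcal RI\rangle+O(p^\gamma\chi). \tag{6.8}$$

**Proof.** Let $I^\sharp=I(H,\mathbf h)$. Then $I^\sharp-I$ has order $\gamma-1$, and $\{I^\sharp,H\}=0$ because $H$ is rotation invariant. Define

$$\tilde I=I^\sharp-\Pi\cdot\{I^\sharp,G\}-\mathcal J\mathcal RI.$$

The bracket $\{I^\sharp,G\}$ has order $\gamma+1/2$ and $\Pi=O(p^{-1})$, which gives the first statement. By (6.5),

$$\frac d{dt}I^\sharp=\Pi\cdot\{I^\sharp,Y\}+\mathcal RI+O(p^\gamma\chi).$$

The Jacobi identity gives $\{\{I^\sharp,G\},H\}=\{I^\sharp,\{G,H\}\}$. Hence (6.2), (6.5) and (6.7) yield

$$\frac d{dt}\,\Pi\cdot\{I^\sharp,G\}=\Pi\cdot\{I^\sharp,\{G,H\}\}+O(p^\gamma\chi)=\Pi\cdot\{I^\sharp,Y\}+O(p^\gamma\chi).$$

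Finally, $\mathcal J\mathcal RI$ has order $\gamma-3/2$. By (6.5) and (6.6), its time derivative is $\mathcal RI-\langle\mathcal RI\rangle+O(p^\gamma\chi)$. Subtraction proves the second statement. □

We apply this to five functions. Appendix C shows that

$$\begin{gathered}\langle\mathcal Rp^{-1/2}\rangle=\beta\eta^3p^{-7/2},\qquad\langle\mathcal Rp^{3/2}\rangle=-\frac{3\beta}{\sqrt\alpha}\,\Omega,\\ \langle\mathcal R(\varepsilon^2p^{-3/2})\rangle=0,\qquad\langle\mathcal R(\mathbf h/h)\rangle=0,\qquad\langle\mathcal R\mathcal T\rangle=-1.\end{gathered} \tag{6.9}$$

## 7. Inspiral and Collapse

Here we prove Theorem 2.3.

*Step i) Decrease of $p$.* For $t<t_*$ we have $\int_0^\infty\phi=1/R\le2/p_0\le4/p(t)$. Apply (6.8) to $I=p^{-1/2}$, and put $c=\frac12\beta(1-\varepsilon_1^2)^{3/2}$. For large $p_*$ and $0\le s\le t<t_*$ we get

$$p(s)^{-1/2}+c\int_s^tp^{-7/2}\le p(t)^{-1/2}+C\big(p(s)^{-1}+p(t)^{-1}\big).$$

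If $p_*$ is large in terms of $\Lambda$, it follows that

$$p(t)\le(1+Cp_*^{-1/2})\,p(s)\le\tfrac32p(s),\qquad\int_0^tp^{-7/2}\le\frac2c\,p(t)^{-1/2}. \tag{7.1}$$

By the last bound, the set of times with $\lambda\le p\le2\lambda$ has measure at most $C\lambda^3$. In particular, $t_*<\infty$. Using (7.1), and summing over dyadic $\lambda$ for the second estimate, we obtain

$$\int_0^tp^\gamma\chi\le Cp(t)^{\gamma-1/2}\quad(\gamma\le0),\qquad\int_t^{t_*}p^\gamma\chi\le Cp(t)^{\gamma-1/2}\quad(\gamma>\tfrac12). \tag{7.2}$$

*Step ii) The exit time.* By (6.2) and (7.1),

$$|M_1v_1+M_2v_2|(t)\le\frac KR+Cp(t)^{-3/2}+C\int_0^t(p^{-4}+\phi)\le\frac{C_1}{p(t)},$$

where $C_1$ is independent of $\Lambda$ and $p_*$. We fix $\Lambda=2C_1+3K$.

Next, apply (6.8) and (7.2) to $I=\varepsilon^2p^{-3/2}$ and to $I=\mathbf h/h$. This gives (2.8). Together with (7.1), it implies $\varepsilon^2\le\bar\varepsilon^2+Cp_*^{-1/2}<\varepsilon_1^2$. Thus all conditions in (6.1) except $p>p_*$ hold with a margin up to $t_*$. Therefore $p(t_*)=p_*$.

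*Step iii) Time and angle.* Apply (6.8) and (7.2) to $I=\mathcal T$ on $[t,t_*]$. We get

$$\mathcal T(t)-\mathcal T(t_*)=t_*-t+O(p(t)^{5/2}).$$

Since $\mathcal T(t_*)=O(p_*^3)$, this proves (2.7), with a constant depending on $p_*$. In the same way, $I=p^{3/2}$ gives

$$\int_0^{t_*}\Omega\,dt=\frac{\sqrt\alpha}{3\beta}\,p_0^{3/2}+O(p_0).$$

The function $\mathcal J(h/r^2)$ has degree $0$, and its time derivative is $h/r^2-\Omega+O(p^{-5/2}+\chi)$. By (7.2) with $\gamma=1$, the integral of $h/r^2-\Omega$ is $O(p_0^{1/2})$. This proves (2.9).

*Step iv) The particles do not separate again.* We remove the radiation which has already left the atom, and then use energy conservation. In this step, constants are independent of $p_*$.

Put $t_1=t_*-4r(t_*)$. For $t<t_1$, replace each trajectory by its tangent uniform motion at $t_1$. Let $F^\flat$ be the sum of $Z$ and the retarded fields of the modified trajectories. If $t\ge t_*$ and $|y-q_k(t)|\le R_\rho$, then

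$$|y-q_j(t_1)|\le R_\rho+(t-t_*)+r(t_*)+\tfrac12(t_*-t_1)<t-t_1-R_\rho .$$

By the strong Huygens principle, $F^\flat(t,y)=F(t,y)$ at these points. Hence $(q_1,q_2,F^\flat)$ solves (1.1)–(1.2) for $t\ge t_*$, and it has a conserved energy $\mathcal H^\flat$.

We compute $\mathcal H^\flat$ at $t_*$. Let $W(t)$ be the unitary free Maxwell group. As in [7, Section 9], Duhamel's formula shows that the $j$th retarded field differs from the accompanying soliton $e_jF_{v_j}(\cdot-q_j)$ by

$$-e_j\int_{t_1}^{t_*}W(t_*-s)\,\big[a_j(s)\cdot\nabla_vF_{v_j(s)}(\cdot-q_j(s))\big]\,ds.$$

By (4.2), this is $O(p_*^{-1})$ in $L^2$. Also $\|Z\|_{L^2}\le Cp_0^{-1/2}\le Cp_*^{-1}$, and $E_v=E_0+O(v^2)$ in $L^2$. With the Coulomb field $E_C=\sum e_jE_0(\cdot-q_j)$, we therefore have in $L^2$

$$E^\flat=E_C+O(p_*^{-1}),\qquad B^\flat=\sum_je_j\,v_j\wedge E_0(\cdot-q_j)+O(p_*^{-1}).$$

The difference $E^\flat-E_C$ is solenoidal, hence orthogonal to $E_C$. For $r\ge2R_\rho$, Newton's theorem gives

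$$\tfrac12\|E_C\|^2=(e_1^2+e_2^2)m_{\rm e}-\mu\alpha/r.$$

Further, $\frac12\|v\wedge E_0\|^2=\frac23m_{\rm e}v^2$. The magnetic cross term is $O(|v_1||v_2|/r)$, since $|E_0(y)|\le C|y|^{-2}$. Writing $\mathcal H_\infty=\sum(m_j+e_j^2m_{\rm e})$, we conclude that for large $p_*$

$$\mathcal H^\flat=\mathcal H_\infty+\mu H_0+O(p_*^{-3/2})\le\mathcal H_\infty-c/p_*,\qquad c>0.$$

At any later time with $r\ge2R_\rho$, the same orthogonality gives $\mathcal H^\flat\ge\mathcal H_\infty-\mu\alpha/r$. Hence $r\le Cp_*$ for all $t\ge t_*$. □

## 8. The Linearized Equation

It remains to prove Proposition 4.1. The operator $u\mapsto m_ju+e_j^2\kappa*u$ is that of Sommerfeld's linear memory equation; see [15, 16]. For $m_j=e_j=1$, the function $\lambda^2d_j(\lambda)$ is the factor $d$ of the determinant in [7, Section 11] at zero velocity. We follow the argument given there.

**Lemma 8.1.** *i) $d_j(\lambda)\ne0$ for $\operatorname{Re}\lambda>0$ and for $\lambda=0$.*

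*ii) The Wiener condition implies (2.3). For any $\rho$ satisfying (1.3), condition (2.3) excludes at most countably many values of $m_j/e_j^2$.*

**Proof.** Since $\tau\sigma(\tau)=\int|\hat\rho|^2|k|^{-1}\sin(|k|\tau)\,dk$, we have

$$d_j(\lambda)=m_j+\frac23e_j^2\int\frac{|\hat\rho(k)|^2}{k^2+\lambda^2}\,dk\quad(\operatorname{Re}\lambda>0),\qquad d_j(0)=M_j. \tag{8.1}$$

This is positive for real $\lambda\ge0$. For other $\lambda$ in the open half-plane, $\lambda^2$ is not real and $\operatorname{Im}d_j\ne0$. On the imaginary axis, the Sokhotsky–Plemelj formula gives

$$\operatorname{Im}d_j(i\omega)=-\frac{4\pi^2}3e_j^2\,\omega\,|\hat\rho(|\omega|)|^2 .$$

So $d_j(i\omega)=0$ requires $\hat\rho(|\omega|)=0$. The radial profile of $\hat\rho$ is entire and has at most countably many zeros. At each of them, $d_j$ vanishes for at most one value of $m_j/e_j^2$. □

**Proof of Proposition 4.1.** The function $d_j$ is entire. Since $\kappa(0)=0$, we have $d_j(\lambda)=m_j+O(|\lambda|^{-2})$ for $\operatorname{Re}\lambda\ge-1$. By (2.3) and Lemma 8.1, there is $\nu\in(0,1/2)$ such that $d_j$ has no zeros in $\operatorname{Re}\lambda\ge-2\nu$. Shifting the inversion contour, we find that $1/d_j-1/m_j$ is the Laplace transform of a function $\Gamma$ on $t\ge0$ with $|\Gamma(t)|\le Ce^{-2\nu t}$.

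Let $u^+=u\,1_{t>t_0}$ and $z=m_ju^++e_j^2\kappa*u^+$. Then $u^+=z/m_j+\Gamma*z$, and for $t>t_0$

$$|z(t)|\le\delta\|u^+\|_t+g(t)+C\|u\|_{t_0}1_{t\le t_0+\tau_0}.$$

The majorant $\mathcal M(t)=\sup_{t_0<s\le t}e^{\nu(s-t_0)}|u(s)|$ is finite and satisfies

$$\mathcal M(t)\le C\delta\,\mathcal M(t)+C\|u\|_{t_0}+C\sup_{t_0<s\le t}e^{\nu(s-t_0)}g(s).$$

For $C\delta\le1/2$, this gives (4.1). □

## Appendix A. Computing the Self-Force

We prove Lemma 3.2. Let $D(\tau,y)$ solve the wave equation with $D(0)=0$ and $\partial_\tau D(0)=\sigma$. It is smooth, radial in $y$, and supported in $\big||y|-\tau\big|\le2R_\rho$ for $\tau\ge0$. Moreover, $D(\tau,0)=\tau\sigma(\tau)$.

The retarded potentials of a unit charge, convolved with $\rho$, are $\int_{-\infty}^tD(t-s,y-q(s))\,(1,v(s))\,ds$. For speeds at most $1/2$, the self-force is therefore the following functional of the history $V(\tau)=v(t-\tau)$:

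$$S(V)=\int_0^{\tau_0}\mathcal K\Big(\tau,\int_0^\tau V,\ V(0),\ V(\tau)\Big)d\tau,$$

$$\mathcal K(\tau,y,v,w)=-(1-v\cdot w)\nabla D-w\,(\partial_\tau+v\cdot\nabla)D.$$

It is smooth, with bounded derivatives, on the ball of radius $1/2$ in $C([0,\tau_0],\mathbb R^3)$. We need three identities.

*Constant histories.* For constant $V=v$, the second term of $\mathcal K$ is a total derivative in $\tau$. The first integrates to zero, since $\int_0^\infty D(\tau,y+v\tau)\,d\tau=\rho*\varphi_v(y)$ is even in $y$. Thus

$$S(v)=0. \tag{A.1}$$

*Linearization at rest.* We have $\nabla^2D(\tau,0)=\frac13\partial_\tau^2D(\tau,0)\,\mathrm{Id}$. For Lipschitz $V$, integration by parts gives

$$S'(0)V=-\frac23\int\partial_\tau D(\tau,0)\,V(\tau)\,d\tau=\int\kappa\,V'\,d\tau. \tag{A.2}$$

*Linear histories.* Put $\psi(v)=\int D(\tau,v\tau)\,d\tau$. Then $\nabla\psi=\int\tau\nabla D\,d\tau$ and $\nabla^2\psi=\int\tau^2\nabla^2D\,d\tau$, with $D$ evaluated at $(\tau,v\tau)$. For a constant vector $a$,

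$$S'(v)[-\tau a]=\int\Big[\frac{\tau^2}2(1-v^2)\nabla^2D\,a-\tau(v\cdot a)\nabla D+\tau a\frac{dD}{d\tau}+\frac{\tau^2}2v\frac d{d\tau}(a\cdot\nabla D)\Big]d\tau.$$

Integrating the last two terms by parts, we get

$$S'(v)[-\tau a]=\tfrac12\nabla_v^2\big[(1-v^2)\psi\big]a. \tag{A.3}$$

Now let $A(\tau)=a(t-\tau)$ and $v=v(t)$. By (A.1), $S(V)=S'(0)(V-v)+O(\|v\|_t\|a\|_t)$. Also by (A.1), $S'(v)$ and $S''(v)$ vanish when all their arguments are constant. Therefore

$$\frac d{dt}S(V)=S'(V)A=S'(0)(A-a(t))+O(|v|\|\dot a\|_t+Q_1),$$

$$\frac{d^2}{dt^2}S(V)=S'(V)\dot A+S''(V)(A,A)=S'(0)(\dot A-\dot a(t))+O(|v|\|\ddot a\|_t+Q_2).$$

By (A.2), the three main terms equal $-\kappa*a^{(l)}$, $l=0,1,2$. The derivatives of the bare momentum equal $ma^{(l)}$ up to the same errors. This proves (3.5).

For (3.6), write $V=v-\tau a+\frac12\tau^2\dot a+O(\|\ddot a\|_t)$ and expand $S$ at $v$. By (A.2), $S'(0)[\frac12\tau^2\dot a]=\dot a\int\tau\kappa\,d\tau=\dot a/(6\pi)$. Together with (A.3), this gives

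$$\mathcal N=\frac d{dt}\nabla_v\Big[-m\sqrt{1-v^2}-\frac{e^2}2(1-v^2)\psi\Big]-\frac{e^2}{6\pi}\dot a+O\big(\|a\|_t^2+|v||\dot a|+\|\ddot a\|_t\big).$$

Finally,

$$\psi(v)=\int\frac{|\hat\rho|^2\,dk}{k^2-(k\cdot v)^2}=2m_{\rm e}\Big(1+\frac{v^2}3+\frac{|v|^4}5+\dots\Big).$$

So the square bracket equals $\text{const}+\frac12Mv^2+\frac18M^*|v|^4+O(|v|^6)$, and (3.6) follows. □

## Appendix B. Computing the Mutual Force

We prove Lemma 3.3. The force $X_{jk}$ is the integral, against $\sigma(z)\,dz$, of the Lorentz force of the Liénard–Wiechert field of $q_k$ at the point $y=q_j(t)+z$. Let $s$ be the retarded time and $\xi=y-q_k(s)$. Then $|\xi|=t-s\asymp r$ and $s\in I_t$. By the Liénard–Wiechert formulas [13, §63], this force has the form

$$\frac{\xi}{4\pi|\xi|^3}+\frac{g_0}{|\xi|^2}+\frac{g_1\,a_k(s)}{|\xi|}. \tag{B.1}$$

Here $g_0,g_1$ are smooth functions of $\hat\xi=\xi/|\xi|$, $v_j(t)$ and $v_k(s)$, and $g_0$ vanishes when both velocities do. This proves i).

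Under the hypothesis of ii), the identity $\dot s=(1-\hat\xi\cdot v_j)/(1-\hat\xi\cdot v_k(s))$ gives $\dot s=1+O(r^{-1/2})$ and $\ddot s=O(r^{-2})$. Consequently, with the right hand sides taken at time $t$,

$$\xi=q_j-q_k+O(r^{1/2}),\qquad\dot\xi=v_j-v_k+O(r^{-1}),\qquad\ddot\xi=O(r^{-2}).$$

Differentiating (B.1) once and twice now gives (3.7).

For iii), first replace $q_k$ on $I_t$ by its cubic Taylor polynomial at $t$. The $l$th derivative changes by $O(r^{4-l}[\ddot a]_t)$, $l=0,1,2$. All convex combinations of the two trajectories satisfy $|v|\le Cr^{-1/2}$, $|a|\le Cr^{-2}$ and $|\dot a|\le Cr^{-3}$. The retarded time changes by $O(\sup|\delta q|)$. Hence (B.1) changes by at most

$$C\sup_{I_t}\big(r^{-3}|\delta q|+r^{-2}|\delta v|+r^{-1}|\delta a|\big)\le Cr[\ddot a]_t .$$

For the cubic trajectory, the force is $r^{-2}$ times an analytic function of $(y-q_k)/r$ and of the small vectors $v_j,\ v_k,\ ra_k,\ r^2\dot a_k$. Give these vectors the weights $1,1,2,3$. The terms of weight at least $4$ contribute $O(r^{-4}+r^{-1/2}|\dot a_k|)$. The remaining terms are found from Lagrange's inversion formula for the potentials, as in [13, §§65, 75]. With $\Delta=|y-q_k(t)|$,

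$$4\pi(\Phi,\mathbf A)=\sum_{l\ge0}\frac{(-1)^l}{l!}\,\partial_t^l\big[\Delta^{l-1}(1,v_k)\big].$$

We need only

$$4\pi\Phi=\frac1\Delta+\frac12\partial_t^2\Delta-\frac16\partial_t^3\Delta^2+\dots,\qquad4\pi\mathbf A=\frac{v_k}\Delta-a_k+\dots$$

Put $n=\nabla\Delta$ and $\mathbf A_D=v_k/\Delta+\frac12\partial_tn=(v_k+(n\cdot v_k)n)/(2\Delta)$. Up to terms of weight $4$ in $E$ and weight $3$ in $B$,

$$4\pi E=-\nabla\frac1\Delta-\partial_t\mathbf A_D+\frac23\dot a_k,\qquad4\pi B=\nabla\wedge\mathbf A_D .$$

The Lorentz force of the potentials $(1/\Delta,\mathbf A_D)/(4\pi)$ at $y=q_j$ is the Euler–Lagrange expression in (3.8). Since $\sigma$ is even and has integral $1$, the integration over $z$ changes the retained terms by $O(r^{-4})$. □

## Appendix C. Averages over Kepler Orbits

On a Kepler orbit, $dt=r^2d\theta/h$ and $p/r=1+\varepsilon\cos\theta$. Hence

$$\langle r^{-2}\rangle=\frac\Omega h=\frac{\eta^3}{p^2},\qquad\langle r^{-3}\rangle=\frac{\eta^3}{p^3},\qquad\langle r^{-4}\rangle=\frac{\eta^3}{p^4}\Big(1+\frac{\varepsilon^2}2\Big). \tag{C.1}$$

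Also $\langle r^{-1}\rangle=-2H_0/\alpha$ by the virial theorem.

**Proof of Lemma 6.2.** Substitute $w^2=2H_0+2\alpha/r$ and $(n\cdot w)^2=w^2-h^2/r^2$ into (6.3). By (C.1),

$$\langle H_1\rangle=-\frac{k_5\Omega}h+\text{a function of }H_0,\qquad k_5=4\alpha^2k_1+3\alpha k_2>0. \tag{C.2}$$

Let $\boldsymbol\varepsilon=\alpha^{-1}w\wedge\mathbf h-n$ be the eccentricity vector, and $\hat{\mathbf h}=\mathbf h/h$. The functions $w$ and $\{n,H_0\}=(w-(n\cdot w)n)/r$ have mean zero. So $\langle Y\rangle=2(\alpha k_3+k_4)\langle w/r\rangle$. In terms of the eccentric anomaly $u$, the orbit is $x=p\eta^{-2}(\cos u-\varepsilon,\ \eta\sin u)$, and

$$\oint\frac{dx}r=\Big(0,\ \eta\int_0^{2\pi}\frac{\cos u\,du}{1-\varepsilon\cos u}\Big)=\Big(0,\ \frac{2\pi\varepsilon}{1+\eta}\Big).$$

Therefore

$$\langle Y\rangle=\frac{2(\alpha k_3+k_4)\,\Omega}{1+\eta}\ \hat{\mathbf h}\wedge\boldsymbol\varepsilon. \tag{C.3}$$

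Define

$$G_1=\frac{2(\alpha k_3+k_4)\,h^2}{k_5(1+\eta)}\,\boldsymbol\varepsilon .$$

This is a first integral of the Kepler flow, of degree $1$, and it is smooth also at circular orbits. The Hamiltonian flows of its components commute with $g^t$ and preserve $\Omega$. Hence $\langle\{G_1,H_1\}\rangle=\{G_1,\langle H_1\rangle\}$. Since $\{\boldsymbol\varepsilon,h\}=\hat{\mathbf h}\wedge\boldsymbol\varepsilon$, (C.2) and (C.3) show that this equals $\langle Y\rangle$.

Thus $G_0=\mathcal J(Y-\{G_1,H_1\})$ has degree $0$ and satisfies $\{G_0,H_0\}=Y-\{G_1,H_1\}$. For $G=G_1+G_0$ we get $\{G,H\}-Y=\{G_0,H_1\}$, which has degree $-5/2$. □

**Proof of (6.9).** We have $\mathcal R\mathbf h=-\beta r^{-3}\mathbf h$, so $\mathcal R\hat{\mathbf h}=0$. Further, $\mathcal RH_0=-\beta\,w\cdot\{x/r^3,H_0\}$. Integration by parts over a period gives $\langle\mathcal RH_0\rangle=-\alpha\beta\langle r^{-4}\rangle$. By (C.1),

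$$\langle\mathcal Rp\rangle=-2\beta\eta^3p^{-2},\qquad\langle\mathcal R\varepsilon^2\rangle=-3\beta\eta^3\varepsilon^2p^{-3}.$$

The map $I\mapsto\langle\mathcal RI\rangle$ obeys the chain rule on first integrals. This gives the first three formulas of (6.9), and also

$$\frac{\langle\mathcal R\mathcal T\rangle}{\mathcal T}=-\frac{3\beta\eta}{2p^3}\big[4\eta^2+(1+3\eta)(1-\eta)\big]=-\frac{3\beta\eta(1+\eta)^2}{2p^3}=-\frac1{\mathcal T}.\qquad\square$$
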